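\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint,framed}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}
\def\BB{{\mathbb B}}\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cH{{\mathcal H}}\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}\def\cR{{\mathcal R}}\def\cV{{\mathcal V}}
\def\ep{\varepsilon}\let\wh=\widehat
\def\Id{\mathop{\rm Id}\nolimits}
\def\div{\mathop{\rm div}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\cof{\mathop{\rm cof}\nolimits}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title[Suspensions in a Navier--Stokes fluid]{The effective equations for rigid balls moving in a Navier--Stokes fluid}
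\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study many small rigid balls that move freely in an incompressible Navier--Stokes fluid in dimension two or three, keeping the inertia of both phases. Suppose that the balls start from a cubic lattice, \emph{at any volume fraction below contact}, and that the initial velocity is bounded in $H^1$. We prove that the flow is Lipschitz and free of collisions on a time interval independent of the number of balls, and for all time if the velocity is small. The solutions converge to that of a homogenized system whose viscosity depends on the deformation gradient. For such data, this justifies the model obtained formally by L\'evy and Sanchez-Palencia in 1983. For dilute suspensions \emph{with no periodicity}, we prove Einstein's viscosity law for the evolution problem, as long as the flow of the pure fluid is regular. Both results rest on the time-weighted estimates and shift of integrability that Danchin and Mucha devised for fluids with rough density.
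\end{abstract}
\maketitle

\section{Introduction}

In 1906, Einstein \cite{E} asked how a cloud of small rigid particles changes the viscosity of a liquid. A basic task in the theory of suspensions has since been to derive macroscopic equations from the laws that govern the liquid and each particle. We carry out this derivation in two regimes.

Consider $N$ disjoint balls $B_i(t)=B(X_i(t),\ep)$ of density $\rho_s>0$ in the torus $\T^d=\R^d/\Z^d$, $d=2,3$. Their union is $S(t)$, and the volume fraction is $\phi:=|S(t)|$. The remaining domain $\Omega(t)$ is filled with a fluid of unit density and viscosity. The velocity $u$ is continuous across the spheres and satisfies
$$
\begin{array}{ll}
u_t+u\cdot\nabla u=\div\sigma,\quad \div u=0,\quad \sigma=2Du-p\Id&\hbox{in }\Omega(t),\\[1ex]
u=X_i'(t)+R_i(t)(x-X_i(t))&\hbox{in }B_i(t),\\[1ex]
\displaystyle\rho_s\int_{B_i}(u_t+u\cdot\nabla u)\cdot r\,dx=\int_{\partial B_i}\sigma\nu\cdot r&\hbox{for all rigid fields } r.
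\end{array}\leqno(FS)
$$
Here $Du$ is the symmetric part of $\nabla u$, the matrices $R_i$ are skew-symmetric, and $\nu$ is the outer normal to $B_i$. The last line contains Newton's laws for linear and angular momentum. With $\rho:=1_\Omega+\rho_s1_S$, regular solutions obey:
\begin{itemize}
\item The balance of energy:
\begin{equation}\label{eq:ene}
\frac12\frac d{dt}\int\rho|u|^2\,dx+\int|\nabla u|^2\,dx=0.
\end{equation}
\item The conservation of momentum: $\int\rho u\,dx$ does not depend on time.
\end{itemize}

For fixed $N$, the Cauchy problem is classical (see \cite{DE,T}). The work on large $N$ follows three directions.
\begin{itemize}
\item \emph{Frozen particles.} One prescribes the positions and solves a stationary Stokes problem. Einstein's value $1+\frac52\phi$ for the viscosity in dimension three is then justified in great generality \cite{HM,NS,HW,GH}, and an effective viscosity exists at positive volume fraction \cite{DG}.
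\smallbreak
\item \emph{Moving particles in a fluid without inertia.} The closest result to ours is due to R.~H\"ofer and R.~Schubert \cite{HS}. They obtained Einstein's correction for inertialess spheres settling in a Stokes flow, if the initial distances are at least of order $N^{-1/3}$ and $\phi\log N\to0$. Particles of other shapes are treated in \cite{D}, also in a dilute regime.
\smallbreak
\item \emph{Moving particles in a Navier--Stokes fluid.} A single shrinking body leaves no trace in the limit \cite{LT,HI}. The same holds for a number of bodies that grows like $|\log\ep|$, see \cite{FRZ}. These results do not give a correction to the viscosity.
\end{itemize}
At positive volume fraction, T.~L\'evy and E.~Sanchez-Palencia \cite{LSP} found by formal two-scale expansions that a periodic suspension should behave like an anisotropic fluid, whose microstructure is deformed by the macroscopic flow. We know of no proof of this, even without inertia. The obstacle is that homogenization needs information on the positions of the particles, and these are among the unknowns. Our aim is to show that
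\begin{itemize}
\item for balls that start from a lattice, with fixed $\phi$, the solutions of $(FS)$ exist on a common time interval and converge to the solution of such a model;
\item for dilute configurations with no structure, Einstein's law holds for $(FS)$.
\end{itemize}

In both cases, the heart of the matter is a bound for $\nabla u$ in $L_1(0,T;L_\infty)$ that does not depend on $N$. We get it by regarding the suspension as one incompressible fluid with a rough density, and by following the scheme of R.~Danchin and P.B.~Mucha \cite{DM}. First, time-weighted energy estimates give regularity for the acceleration without any derivative of the density. Next, the momentum equation is read as a stationary problem, and integrability is shifted from time to space. In \cite{DM} the stationary problem is the Stokes system. Here it carries $N$ rigidity constraints, and we have to supply estimates that are uniform in $N$.

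\medbreak
We write $\|\cdot\|_p$ for the norm of $L_p(\T^d)$ and $(\nabla u)_{jk}=\partial_ku_j$. The convective derivative is $\dot z:=z_t+u\cdot\nabla z$, the flow of $u$ is $\Phi_t$, and $\PP$ is the Leray projector. Functions and balls are lifted to $\R^d$ when convenient. Given the balls, $\cA$ is the space of $H^1$ vector fields that are affine on each of them, and $\cV:=\{\varphi\in\cA:\ \div\varphi=0,\ D\varphi=0\hbox{ in }S\}$.

The results are stated in Section \ref{s:results}. Section \ref{s:existence} contains the uniform estimates and the proof of existence, and Section \ref{s:limit} the passage to the limit. Some auxiliary lemmas and the local theory for fixed $N$ are in the appendix.

\section{Results}\label{s:results}

A \emph{strong solution} of $(FS)$ on $[0,T]$ is one for which the closed balls stay disjoint, $u\in\cC([0,T];H^1)$, $u_t\in L_2(0,T;L_2)$, and $\nabla^2u$, $\nabla p$ are square integrable over the space-time fluid domain. The uniform bound that we shall prove is
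\begin{equation}\label{eq:main}
\sup_{[0,T]}\|u\|_{H^1}^2+\int_0^T\Bigl(\|\dot u\|_2^2+t\|\nabla\dot u\|_2^2+t^{9/10}\|\nabla u\|_\infty^2\Bigr)dt\leq C.
\end{equation}
By the Cauchy--Schwarz inequality, it controls $\nabla u$ in $L_1(0,T;L_\infty)$.

Fix $a\in(0,1/2)$. For a matrix $G$ with $|G-\Id|\leq\frac12-a$, define a symmetric linear map $\BB(G)$ on the symmetric trace-free matrices by
\begin{equation}\label{eq:cell}
E:\BB(G)E:=\min_w\fint_{\R^d/G\Z^d}2|Dw|^2\,dx.
\end{equation}
The minimum is over divergence-free fields $w$ such that $w-Ex$ is $G\Z^d$-periodic and $Dw=0$ in $B(0,a)$. With $\bar\rho:=1+(\rho_s-1)|B(0,a)|$, the homogenized system reads
$$
\begin{array}{l}
\bar\rho\,(U_t+U\cdot\nabla U)-\div\bigl(\BB(G)DU\bigr)+\nabla P=0,\qquad\div U=0,\\[1ex]
G_t+U\cdot\nabla G=\nabla U\,G,\qquad (U,G)|_{t=0}=(U_0,\Id).
\end{array}\leqno(H)
$$

\begin{framed}
\begin{thm}\label{thm:per}
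Let $a\in(0,1/2)$, $\rho_s>0$ and $M>0$. There exist $T>0$ and $C$ with the following properties. Let $\ell=1/m$ for an integer $m\geq2$. Place a ball of radius $\ep=a\ell$ at each point of $\Gamma:=\ell\Z^d/\Z^d$, and take $u_0\in\cV$ with $\|u_0\|_{H^1}\leq M$.

{\rm(i)} System $(FS)$ has a unique strong solution on $[0,T]$. It satisfies \eqref{eq:main}, and the centers stay at mutual distance at least $(\frac12+a)\ell$.

{\rm(ii)} If $u_0\to U_0$ in $L_2$ as $m\to\infty$, then $u\to U$ in $\cC([0,T];L_2)$, and $\Phi$ converges uniformly to the flow of $U$. Here $(U,G)$ is the only solution of $(H)$ with $|G-\Id|\leq\frac12-a$ and
\begin{equation}\label{eq:class}
U\in L_\infty(0,T;H^1),\quad t^{9/20}\nabla U\in L_2(0,T;L_\infty),\quad G\in L_\infty(0,T;W^1_3).
\end{equation}

Moreover, there is $c=c(a,\rho_s)>0$ such that, if $\|\nabla u_0\|_2\leq c$, then {\rm(i)} and {\rm(ii)} hold for every $T>0$.
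\end{thm}
\end{framed}

For general configurations, we measure dilution by
$$
\eta(t):=\max_i\sum_{k\neq i}\frac{\ep^d}{|X_i(t)-X_k(t)|^d}\cdotp
$$
Einstein's law corresponds to the following system, where $\phi n$ is the local volume fraction:
$$
\begin{array}{l}
\bigl(1+(\rho_s-1)\phi n\bigr)(W_t+W\cdot\nabla W)-\div\Bigl(2\bigl(1+\tfrac{d+2}2\phi n\bigr)DW\Bigr)+\nabla P=0,\\[1ex]
\div W=0,\qquad n_t+W\cdot\nabla n=0.
\end{array}\leqno(E_\phi)
$$
A \emph{weak solution} of $(E_\phi)$ is a distributional solution with $0\leq n\leq\|n_0\|_\infty$ that satisfies the energy inequality. For small $\phi$, such solutions are given by the construction in \cite[Chap.~2]{PLL}.

\begin{framed}
\begin{thm}\label{thm:dil}
Fix $\rho_s>0$. Let $U\in\cC([0,T];H^1)\cap L_2(0,T;H^2)$ solve the Navier--Stokes equations with datum $U_0$; thus $T$ is arbitrary if $d=2$. Consider a sequence of data for $(FS)$ such that $\ep\to0$, $\eta(0)\to0$, and $u_0\in\cV$ is bounded in $H^1$ and tends to $U_0$ in $L_2$.

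{\rm(i)} Far enough in the sequence, $(FS)$ has a unique strong solution on $[0,T]$, and \eqref{eq:main} holds uniformly. Furthermore, $u\to U$ in $\cC([0,T];L_2)\cap L_2(0,T;H^1)$, and $\Phi$ converges uniformly to the flow of $U$.

{\rm(ii)} Assume also that the probability measures $\mu_0:=\phi^{-1}1_{S(0)}\,dx$ converge weakly to some $n_0\in L_\infty$, that $\|u_0-U_0\|_{H^{-1}}=o(\phi)$, and that for some $s>d-2$ and $M>0$,
\begin{equation}\label{eq:frost}
\mu_0(B(x,r))\leq Mr^s\quad\hbox{for all }x\in\T^d,\ r>0.
\end{equation}
Then, for any weak solutions $(n^\phi,W^\phi)$ of $(E_\phi)$ with data $(n_0,U_0)$,
$$
\|u-W^\phi\|_{L_2(0,T;L_2)}=o(\phi).
$$
\end{thm}
\end{framed}

The hypotheses are easy to check for well separated balls.

\begin{framed}
\begin{cor}\label{cor:sep}
Let $N\to\infty$. Assume that the initial centers are at mutual distance at least $cN^{-1/d}$, that their empirical measures converge weakly, and that
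$$
\phi\log N\to0,\qquad N\ep^s\geq1\quad\hbox{for some fixed }s\in(d-2,d).
$$
Then, for any divergence-free $U_0\in H^2$, there are initial velocities $u_0$ for which all the hypotheses of Theorem \ref{thm:dil} on the data hold.
\end{cor}
\end{framed}
\begin{proof}
Counting the centers in dyadic shells gives $\eta(0)\leq C\phi\log N$. For $r\geq N^{-1/d}$ we have $\mu_0(B(x,r))\leq Cr^d$, so the limit $n_0$ is bounded. For smaller $r$, we have $\mu_0(B(x,r))\leq CN^{-1}\min(1,(r/\ep)^d)\leq Cr^s$.

Subtract from $U_0$ the fields that Lemma \ref{l:lift}(a) associates with its restrictions to the balls. This gives $u_0\in\cV$, bounded in $H^1$, with $\|u_0-U_0\|_2\leq C\ep\|\nabla U_0\|_{L_2(S)}$. By the trace inequality \eqref{eq:trace} below, this is $O(\ep\sqrt\phi)$. It is $o(\phi)$ because $\phi\geq\ep^{d-s}$.
\end{proof}

\begin{rmk}
The same construction shows that every divergence-free $U_0\in H^1$ is allowed in Theorem \ref{thm:per}. Since $X_i(t)=\Phi_t(X_i(0))$, both theorems identify the limit trajectory of every ball. In Theorem \ref{thm:dil}{\rm(i)}, the number of balls may be bounded.
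\end{rmk}

\begin{rmk}
For large data, Theorem \ref{thm:per} is local in time, even if $d=2$. We prove nothing about disordered configurations at fixed volume fraction.
\end{rmk}

Let us describe the proofs. The field $u_t$ jumps across the spheres, so we run the time-weighted estimates of \cite{DM} on $\dot u$, as D.~Hoff \cite{H} did for compressible flows. The field $\dot u$ is affine on each ball, and it becomes an admissible test function once $\sigma$ is suitably extended inside the balls. With $\Sigma:=(\nabla u,\sigma)$, everything then reduces to two \emph{stationary} inequalities:
\begin{equation}\label{eq:stat}
\|\Sigma\|_5\leq K_0\|\dot u\|_2,\qquad\|\Sigma\|_\infty\leq K_0\,\cN,\qquad\hbox{where }\ \cN:=\|\dot u\|_2^{1/10}\|\dot u\|_{H^1}^{9/10}.
\end{equation}
The first one closes the energy estimates, which bound $\sqrt t\,\dot u$ in $L_2(0,T;H^1)$. Since $\cN$ involves less than a full derivative of $\dot u$, it is then integrable in time, and the second inequality gives the Lipschitz bound.

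In the dilute case, \eqref{eq:stat} follows from the weakness of the interactions, in the spirit of the method of reflections \cite{NS,HS}. At fixed volume fraction the interactions are not weak, and the derivatives of $\Sigma$ are of order $1/\ell$. We use Lagrangian coordinates, as in \cite{DM-cpam,DM}. There the balls are at rest, so \emph{translations by $\Gamma$ remain an exact symmetry at all times}. We may therefore replace derivatives with finite differences along $\Gamma$, a device familiar for equations with periodic coefficients (see e.g. \cite{MS}). Regularity of order $19/10$ in that sense costs only $\cN$, and it bounds $\Sigma$ on every cell. It also shows that the configuration stays locally periodic, which is what we need to identify the limit.

\section{The proof of existence in Theorems \ref{thm:per} and \ref{thm:dil}}\label{s:existence}

By Proposition \ref{p:local}, there is a unique maximal strong solution on some interval $[0,T_{\max})$. For $t>0$ it is smooth in each phase, up to the boundary. The operator $\partial_t+u\cdot\nabla$ is tangent to the moving spheres, so $\dot u$ is continuous across them and $\dot u(t)\in\cA$. Constants may depend on $d$ and $\rho_s$ throughout.

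\subsection{The stress inside the balls}

For $0<\kappa\leq1$, we call a configuration \emph{$\kappa$-separated} if the balls $B(X_i,(1+\kappa)\ep)$ are disjoint. A \emph{reaction} is a matrix field $\Theta\in L_2$ that is a scalar function times $\Id$ in $\Omega$, is a constant symmetric matrix on each ball, and satisfies $\int\tr\Theta=0$. A pair $(L,\sigma)$ of $L_2$ matrix fields is \emph{admissible} if
\begin{itemize}
\item $\tr L=0$, and $L$ is a constant skew-symmetric matrix on each ball;
\item $\sigma-L-L^T$ is a reaction.
\end{itemize}
Admissible pairs form a vector space.

Given a solution, we extend its stress to $B_i$ by the constant
$$
\sigma|_{B_i}:=\frac1{|B_i|}\biggl(\int_{\partial B_i}\sigma\nu\otimes(x-X_i)-\rho_s\int_{B_i}\dot u\otimes(x-X_i)\,dx\biggr),
$$
which is symmetric by the balance of angular momentum. Adding a constant $c$ to $p$ changes $\sigma$ by $-c\Id$ on the whole torus, and we fix that constant by $\int\tr\sigma=0$. Then $\Sigma=(\nabla u,\sigma)$ is admissible. Integration by parts in $\Omega$ and the balance of linear momentum give
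\begin{equation}\label{eq:W}
\int\rho\dot u\cdot\varphi\,dx+\int\sigma:\nabla\varphi\,dx=0\qquad\hbox{for all }\varphi\in\cA.
\end{equation}
In particular $\int\rho\dot u=0$, whence $\|\dot u\|_{H^1}\leq C\|\nabla\dot u\|_2$.

\begin{lem}\label{l:L2}
Let $(L,\sigma)$ be admissible for a $\kappa$-separated configuration. Assume that $L=\nabla e+\cE$ with $e\in\cA$, and that $|\int\sigma:\nabla\varphi|\leq b\|\nabla\varphi\|_2$ for all $\varphi\in\cA$. Then
$$\|L\|_2+\|\sigma\|_2\leq C_\kappa(\|\cE\|_2+b).$$
\end{lem}
\begin{proof}
Let $\Theta:=\sigma-L-L^T$, and let $\varphi$ be given by Lemma \ref{l:lift}(b). Then $\Theta:\nabla\varphi=|\Theta|^2$ pointwise, so $\|\Theta\|_2\leq C_\kappa(b+\|L\|_2)$. Next, $\Theta:L=0$ pointwise, so
$$
\tfrac12\|L+L^T\|_2^2=\int\sigma:L\,dx\leq b\|\nabla e\|_2+\|\sigma\|_2\|\cE\|_2.
$$
Korn's inequality $\|\nabla e\|_2^2\leq2\|De\|_2^2$ on the torus gives $\|L\|_2\leq C(\|L+L^T\|_2+\|\cE\|_2)$. We conclude by Young's inequality.
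\end{proof}

Scales below $\ep$ are handled by classical theory. Put $z^*(x):=(\fint_{B(x,5\ep)}|z|^2)^{1/2}$.

\begin{lem}\label{l:small}
If the configuration at time $t>0$ is $\kappa$-separated, then
$$
\|\Sigma\|_5\leq C_\kappa\bigl(\|\Sigma^*\|_5+\|\dot u\|_2\bigr)\quad\hbox{and}\quad
\|\Sigma\|_\infty\leq C_\kappa\bigl(\|\Sigma^*\|_\infty+\|\dot u\|_4\bigr).
$$
\end{lem}
\begin{proof}
In $\Omega$ we have $-\Delta u+\nabla p=-\dot u$. Cover $B(x,\ep)$ with $C_\kappa$ balls so small that their doubles meet at most one particle, and subtract the rigid motion of that particle. After rescaling, the interior and boundary estimates for the Stokes system \cite[Chap.~IV]{Ga} bound $(\nabla u,p)$ in $W^1_r$ by its $L_2$ norm and the $L_r$ norm of the force on the doubled ball. We take $r=2$ and $r=4$, and use $H^1\hookrightarrow L_5$ and $W^1_4\hookrightarrow L_\infty$. As $\Sigma$ is constant on each particle, we get
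$$
\Bigl(\fint_{B(x,\ep)}|\Sigma|^5\Bigr)^{\frac15}\leq C_\kappa\bigl(\Sigma^*(x)+\ep\,\dot u^*(x)\bigr),\qquad
\sup_{B(x,\ep)}|\Sigma|\leq C_\kappa\bigl(\Sigma^*(x)+\ep^{1-\frac d4}\|\dot u\|_4\bigr).
$$
It remains to note that $\ep\|\dot u^*\|_5\leq C\ep^{1-3d/10}\|\dot u\|_2$.
\end{proof}

\subsection{Sobolev regularity and estimates on the acceleration}

Set $Y:=\|\nabla u\|_2$ and $A:=\|\sqrt\rho\,\dot u\|_2$.

\begin{prop}\label{p:dyn}
Assume that $\|\Sigma\|_5\leq K_0\|\dot u\|_2$ on $(0,T)$. Then
\begin{equation}\label{eq:H1}
\frac d{dt}Y^2+A^2\leq C(K_0)\,Y^8.
\end{equation}
If also $Y\leq K$ on $(0,T)$, then, with a constant that is nondecreasing in $T$,
\begin{equation}\label{eq:weight}
\int_0^T\bigl(\|\dot u\|_2^2+t\|\nabla\dot u\|_2^2+t^{9/10}\cN^2\bigr)dt\leq C(K_0,K,T).
\end{equation}
Finally, if $Y(0)\leq c(K_0)$, then $Y$ is nonincreasing and $\int_0^T\cN\,dt\leq C(K_0)Y(0)$.
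\end{prop}
\begin{proof}
Let $L:=\nabla u$. In each phase we have $\nabla\dot u=\dot L+L^2$. The matrix $\dot L$ is trace-free, and it is skew-symmetric in $S$. Therefore, in both phases,
\begin{equation}\label{eq:alg}
\sigma:\dot L=(|Du|^2)^{\textstyle\cdot}\quad\hbox{and}\quad\dot\sigma:\dot L=\tfrac12|\dot L+\dot L^T|^2.
\end{equation}
Taking $\varphi=\dot u$ in \eqref{eq:W} thus yields
$$
\frac12\frac d{dt}Y^2+A^2=-J,\qquad J:=\int\sigma:L^2\,dx.
$$
By H\"older's inequality and interpolation,
\begin{equation}\label{eq:J}
|J|\leq\|\sigma\|_5\|L\|_{5/2}^2\leq CA^{5/3}Y^{4/3}\leq\tfrac14A^2+CY^8.
\end{equation}
This proves \eqref{eq:H1}.

Next, fix $t_0>0$, and let $\varphi$ solve $\dot\varphi=0$ near $t_0$ with $\varphi(t_0)=\dot u(t_0)$. The flow is rigid on each ball, so $\varphi(t)\in\cA$. We have $(\nabla\varphi)^{\textstyle\cdot}=-\nabla\varphi\,L$. Differentiating \eqref{eq:W} at $t_0$ gives
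$$
\frac12\frac d{dt}A^2+\int\dot\sigma:\nabla\dot u\,dx=\int\sigma:(\nabla\dot u\,L)\,dx.
$$
We have no bound for $\dot\sigma$. As is done for the pressure in \cite{LSZ}, we remove it by means of a total derivative. By \eqref{eq:alg},
$$
\int\dot\sigma:\nabla\dot u\,dx=\frac12\|\dot L+\dot L^T\|_2^2+\frac{dJ}{dt}-\int\sigma:(\dot LL+L\dot L)\,dx.
$$
Korn's inequality gives $\|\dot L+\dot L^T\|_2^2\geq\|\nabla\dot u\|_2^2-4\|L\|_4^4$. The remaining integrals are at most $C\|\Sigma\|_4^2\|\nabla\dot u\|_2+C\|\Sigma\|_4^4$. Hence
\begin{equation}\label{eq:second}
\frac d{dt}\Bigl(\frac12A^2+J\Bigr)+\frac14\|\nabla\dot u\|_2^2\leq C\|\Sigma\|_4^4\leq CA^4.
\end{equation}

Suppose that $Y\leq K$. By \eqref{eq:J}, there is $c_K\geq0$ such that $H:=\frac12A^2+J+c_K$ satisfies $\frac14A^2\leq H\leq A^2+2c_K$. Then, for $0<t_0<t$,
\begin{equation}\label{eq:tH}
\frac d{dt}\bigl((t-t_0)H\bigr)+\frac{t-t_0}4\|\nabla\dot u\|_2^2\leq H+CA^2\,(t-t_0)H.
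\end{equation}
Inequality \eqref{eq:H1} bounds $\int_0^TA^2$. We apply Gronwall's lemma and let $t_0\to0$ to bound $\int_0^Tt\|\nabla\dot u\|_2^2$. Since $t^{9/10}\cN^2\leq\|\dot u\|_2^2+t\|\dot u\|_{H^1}^2$, we have \eqref{eq:weight}.

For the last statement, note that $Y\leq\|\Sigma\|_5\leq CA$, so \eqref{eq:J} gives $|J|\leq CYA^2$. If $Y(0)$ is small, it follows that $\frac d{dt}Y^2+A^2\leq0$. Thus $Y$ decays exponentially and $\int_k^TA^2\leq Y(k)^2$. We may take $c_K=0$, and \eqref{eq:tH} with $t_0=k$ bounds the integral of $\cN$ over $(k,k+1)\cap(0,T)$ by $CY(k)$. We then sum over the integers $k$.
\end{proof}

For fixed $\ep$, Lemma \ref{l:L2} gives $\|\Sigma^*\|_\infty\leq C_\ep\|\Sigma\|_2\leq C_{\ep,\kappa}\|\dot u\|_2$. Also $\|\dot u\|_4\leq C\cN$. By Lemma \ref{l:small}, \eqref{eq:stat} therefore holds on $(0,T]$ for every $T<T_{\max}$, with a constant that is not yet uniform. So every strong solution has $\nabla u\in L_1(0,T;L_\infty)$. Its flow $\Phi_t$ is bi-Lipschitz, preserves the measure and is rigid on each ball, and $F:=\nabla\Phi$ is continuous from $[0,T_{\max})$ to $L_\infty$.

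\subsection{Shift of integrability along the lattice}

We now work in the setting of Theorem \ref{thm:per}, and constants may depend on $a$. Let $Q:=[-\frac12,\frac12)^d$. We denote by $\langle z\rangle$ the function that equals the mean of $z$ on each cell $j+\ell Q$, $j\in\Gamma$, and we set $z^\flat:=\langle|z|^2\rangle^{1/2}$. For $h\in\Gamma$, let $|h|$ be the distance to $0$ in $\T^d$ and $\delta_hz:=z(\cdot+h)-z$. With $\gamma:=19/10$, define
$$
[z]_r:=\max_{h\in\Gamma\setminus\{0\}}|h|^{-r}\|\delta_h^2z\|_2\quad\hbox{and}\quad\|z\|_\cB:=\|z\|_\infty+[z]_\gamma.
$$
These seminorms vanish on $\Gamma$-periodic functions, however rough. The next lemma is proved in the appendix.

\begin{lem}\label{l:diff}
With constants independent of $\ell$, we have for all $h\in\Gamma\setminus\{0\}$,
\begin{gather}
\|z^\flat\|_5\leq C\bigl(\|z\|_2+[z]_{\gamma/2}\bigr),\label{eq:d1}\\
\|z^\flat\|_\infty+|h|^{-1/4}\|(\delta_hz)^\flat\|_\infty\leq C\bigl(\|z\|_2+[z]_\gamma\bigr),\label{eq:d2}\\
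\|\delta_hz\|_4\leq C|h|^{\gamma/2}\|z\|_\cB,\qquad\|zz'\|_\cB\leq C\|z\|_\cB\|z'\|_\cB.\label{eq:d3}
\end{gather}
\end{lem}

For any field $z$, we write $\wh z:=z\circ\Phi_t$.

\begin{prop}\label{p:per}
There exist $\theta\in(0,\frac12-a]$ and $K_0$, independent of $\ell$, such that at any time $t>0$ with $\|F-\Id\|_\cB\leq\theta$,
$$
\|\Sigma\|_5\leq K_0\|\dot u\|_2\quad\hbox{and}\quad\|\wh\Sigma\|_\cB\leq K_0\,\cN.
$$
\end{prop}
\begin{proof}
The centers are at mutual distance at least $(1-\theta)\ell\geq(\frac12+a)\ell$. So the initial and current configurations are $\kappa$-separated, with $\kappa=\kappa(a)$. The preimage under $\Phi_t$ of a ball of radius $5\ep$ meets a bounded number of cells. Lemma \ref{l:small} thus gives
\begin{equation}\label{eq:cells}
\|\Sigma\|_5\leq C\bigl(\|\wh\Sigma^\flat\|_5+\|\dot u\|_2\bigr),\qquad\|\Sigma\|_\infty\leq C\bigl(\|\wh\Sigma^\flat\|_\infty+\cN\bigr).
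\end{equation}

Let $\cA_0$ and $\rho_0$ correspond to the initial configuration. The pair $\wh\Sigma=(\wh L,\wh\sigma)$ is admissible for that configuration, $\wh u\in\cA_0$, and $\wh u_t=\dot u\circ\Phi_t$. The chain rule, and \eqref{eq:W} tested with $\varphi\circ\Phi_t^{-1}$, give
$$
\wh L=\nabla\wh u+\cE,\qquad\int\wh\sigma:\nabla\varphi\,dy=\int\cF:\nabla\varphi\,dy-\int\rho_0\wh u_t\cdot\varphi\,dy\quad(\varphi\in\cA_0),
$$
where $\cE:=\wh L(\Id-F)$ and $\cF:=\wh\sigma(\Id-\cof F)$. Put $\cR:=(\cE,\cF)$. By \eqref{eq:d3}, each entry of $\cR$ is a sum of entries of $\wh\Sigma$ multiplied by functions of norm at most $C\theta$ in $\cB$.

The space $\cA_0$, the density $\rho_0$ and admissibility are all invariant under $\Gamma$. We may therefore apply Lemma \ref{l:L2} to $\wh\Sigma$, $\delta_h\wh\Sigma$ and $\delta_h^2\wh\Sigma$. For $k=1,2$,
$$
\Bigl|\int\rho_0\,\delta_h^k\wh u_t\cdot\varphi\,dy\Bigr|=\Bigl|\int\rho_0\,\delta_h^{k-1}\wh u_t\cdot\delta_{-h}\varphi\,dy\Bigr|\leq C|h|\,\|\delta_h^{k-1}\wh u_t\|_2\|\nabla\varphi\|_2.
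$$
Using also $\int\rho_0\wh u_t=0$, we obtain $\|\wh\Sigma\|_2\leq C(\theta\|\wh\Sigma\|_2+\|\dot u\|_2)$ and
\begin{equation}\label{eq:dk}
\|\delta_h^k\wh\Sigma\|_2\leq C\bigl(\|\delta_h^k\cR\|_2+|h|\,\|\delta_h^{k-1}\wh u_t\|_2\bigr),\qquad k=1,2.
\end{equation}
All the norms of $\wh\Sigma$ used here are finite, since $\wh\Sigma$ is bounded and $\Gamma$ is finite. For small $\theta$, we first get $\|\wh\Sigma\|_2\leq C\|\dot u\|_2$.

By \eqref{eq:d3}, $\|\delta_h\cR\|_2\leq C\theta(\|\delta_h\wh\Sigma\|_2+|h|^{\gamma/2}\|\wh\Sigma\|_4)$. As $\gamma/2<1$, Inequality \eqref{eq:dk} with $k=1$ yields
$$[\wh\Sigma]_{\gamma/2}\leq C\bigl(\|\dot u\|_2+\theta\|\Sigma\|_5\bigr).$$
With \eqref{eq:d1} and \eqref{eq:cells}, this gives $\|\Sigma\|_5\leq C\|\dot u\|_2+C\theta\|\Sigma\|_5$. The first claim follows.

For the second claim, we interpolate between $\|\delta_h\wh u_t\|_2\leq2\|\dot u\|_2$ and $\|\delta_h\wh u_t\|_2\leq C|h|\|\nabla\dot u\|_2$ to get $\|\delta_h\wh u_t\|_2\leq C|h|^{\gamma-1}\cN$. Then \eqref{eq:dk} with $k=2$ and \eqref{eq:d3} give
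$$[\wh\Sigma]_\gamma\leq C\bigl(\cN+\theta\|\wh\Sigma\|_\cB\bigr).$$
By \eqref{eq:d2} and \eqref{eq:cells}, the same bound holds for $\|\Sigma\|_\infty$. We conclude by taking $\theta$ small.
\end{proof}

\subsection{Shift of integrability for dilute configurations}

At a given time $t>0$, let $(v,q_v)$ be the mean-free solution of the Stokes system \emph{without particles},
$$-\Delta v+\nabla q_v=-\rho\dot u,\qquad\div v=0\quad\hbox{in }\T^d.$$
It satisfies
\begin{equation}\label{eq:v}
\|(\nabla v,q_v)\|_{H^1}\leq C\|\dot u\|_2\quad\hbox{and}\quad\|(\nabla v,q_v)\|_\infty\leq C\|\dot u\|_4.
\end{equation}
We write $\overline z:=\sum_i1_{B_i}\fint_{B_i}z$.

\begin{prop}\label{p:dil}
There exist $\eta_0>0$ and $K_0$ such that \eqref{eq:stat} holds whenever $\ep\leq\eta_0$ and $\eta(t)\leq\eta_0$. Moreover, there is then a symmetric trace-free field $g$, supported in $S$, with
\begin{gather}
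\rho\dot u-\Delta u+\nabla q=\div g\quad\hbox{in }\T^d,\label{eq:g}\\
\|\nabla(u-v)\|_2\leq\|g\|_2\leq C\|Dv\|_{L_2(S)},\label{eq:g1}\\
\|\overline g-(d+2)\overline{Dv}\|_2\leq C(\eta+\ep^d)\|Dv\|_{L_2(S)}.\label{eq:g2}
\end{gather}
\end{prop}
\begin{proof}
For small $\eta_0$, the centers are at mutual distance at least $20\ep$. Let $\mathcal Y_i\subset L_2(B_i)$ be the space of all $Dh$ with $h\in H^1(B_i)$ divergence-free. It is closed by Korn's inequality.

By \eqref{eq:W}, the linear form $h\mapsto-\int\nabla(u-v):\nabla h$, defined on divergence-free $H^1$ fields, vanishes on $\cV$. By Lemma \ref{l:lift}(a), it is a bounded function of $Dh|_S\in\bigoplus\mathcal Y_i$. So it equals $\int g:Dh$ for some $g=\sum g_i$ with $g_i\in\mathcal Y_i$. This gives \eqref{eq:g} and the first inequality of \eqref{eq:g1}.

Let $\cK$ map a matrix field $g'$ to $(\nabla w,\pi)$, where $(w,\pi)$ is the mean-free solution of $-\Delta w+\nabla\pi=\div g'$, $\div w=0$. This is a periodic Calder\'on--Zygmund operator. It is bounded on $L_2$ and $L_5$, its kernel is $O(|x|^{-d})$, and the gradient of its kernel is $O(|x|^{-d-1})$. Let $w_i$ be the velocity associated with $g_i$. Since $Du=0$ in $B_i$,
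\begin{equation}\label{eq:refl}
Dw_i=-Dv-\sum_{k\neq i}Dw_k\quad\hbox{in }B_i.
\end{equation}
Testing the equation of $w_i$ with $w_i$ gives $\|\nabla w_i\|_2^2\leq\|g_i\|_2\|Dw_i\|_{L_2(B_i)}$. Testing it with the lifting of $g_i$ from Lemma \ref{l:lift}(a) gives $\|g_i\|_2\leq C\|\nabla w_i\|_2$. Hence $\|g_i\|_2\leq C\|Dw_i\|_{L_2(B_i)}$. With $b_i:=(\fint_{B_i}|g_i|^2)^{1/2}$, Identity \eqref{eq:refl} now implies
$$
b_i\leq C\Bigl(\fint_{B_i}|Dv|^2\Bigr)^{1/2}+C\sum_{k\neq i}\frac{\ep^d}{|X_i-X_k|^d}\,b_k.
$$
The matrix in the last sum is symmetric with row sums at most $\eta$, so its norm on every $\ell_r$ is at most $\eta$. For small $\eta_0$, the function $b:=\sum b_i1_{B_i}$ therefore satisfies
\begin{equation}\label{eq:b}
\|b\|_r\leq C\|Dv\|_{L_r(S)},\qquad2\leq r\leq\infty.
\end{equation}
This completes \eqref{eq:g1}.

To prove \eqref{eq:g2}, let $E$ be a constant symmetric trace-free matrix and $B=B(0,\ep)$. In $\R^d$, the velocity associated with $E1_B$ is $-E\nabla\psi_1+\nabla(E:\nabla^2\psi_2)$, where $\psi_1,\psi_2$ are radial, $\Delta\psi_1=1_B$ and $\Delta\psi_2=\psi_1$. In $B$,
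$$\psi_1=\frac{|x|^2}{2d}+c_1\quad\hbox{and}\quad\psi_2=\frac{|x|^4}{8d(d+2)}+c_2|x|^2+c_3,$$
so that velocity equals $-Ex/(d+2)$ there. Near the origin, the periodic and Euclidean kernels differ by a bounded function. As $g'\mapsto Dw$ is self-adjoint on symmetric fields, we deduce that
$$\fint_{B_i}Dw_i=-\frac1{d+2}\fint_{B_i}g_i+O(\ep^db_i).$$
Averaging \eqref{eq:refl} over $B_i$ and using \eqref{eq:b} gives \eqref{eq:g2}.

We turn to \eqref{eq:stat}. Take $q$ mean-free, and let $\sigma'$ be obtained from $2Du+g-q\Id$ by averaging on each ball. Then $(\nabla u,\sigma')$ is admissible and satisfies \eqref{eq:W}. Lemma \ref{l:L2}, applied to $(0,\sigma-\sigma')$, shows that $\sigma'=\sigma$. Define $z^\sharp$ like $z^*$, but with radius $7\ep$. Then
$$\Sigma^*\leq C\bigl((\nabla v,q_v)^\sharp+\overline g^{\,\sharp}+(\cK g)^\sharp\bigr).$$
We use the $L_2$ bound of $\cK$ if $|x-X_k|\leq10\ep$, and the kernel bounds otherwise. Since $g_k-\overline{g_k}$ has mean zero, this gives
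$$
(\cK g_k)^\sharp(x)\leq\frac{Cb_k}{(1+|x-X_k|/\ep)^d},\qquad
\bigl(\cK(g_k-\overline{g_k})\bigr)^\sharp(x)\leq\frac{Cb_k}{(1+|x-X_k|/\ep)^{d+1}}\cdotp
$$
If $X_i$ is a center nearest to $x$, then $|x-X_k|\geq\frac12|X_i-X_k|$. Summing the first bound thus gives $\|(\cK g)^\sharp\|_\infty\leq C(1+\eta)\|b\|_\infty$. The sum of the second bounds is at most the convolution of $b$ with $C\ep^{-d}(1+|x|/\ep)^{-d-1}$, which is bounded in $L_1$. Hence
$$\|(\cK g)^\sharp\|_5\leq\|\cK\overline g\|_5+C\|b\|_5\leq C\|b\|_5.$$
By \eqref{eq:v} and \eqref{eq:b}, we get $\|\Sigma^*\|_5\leq C\|\dot u\|_2$ and $\|\Sigma^*\|_\infty\leq C\|\dot u\|_4$. Lemma \ref{l:small} concludes the proof.
\end{proof}

\subsection{Existence on a common time interval}

\begin{proof}[Proof of Theorem \ref{thm:per}{\rm(i)}]
Let $T\leq1$. Let $T'\in(0,T]$ be the supremum of the times $t<\min(T,T_{\max})$ such that $\|F-\Id\|_\cB\leq\theta$ on $[0,t]$. Proposition \ref{p:per} gives \eqref{eq:stat} on $(0,T')$. If $T$ is small in terms of $K_0$ and $M$, then \eqref{eq:H1} yields $Y\leq2M$, so \eqref{eq:weight} holds. Since $F_t=\wh LF$, we get from \eqref{eq:d3} that, for $t<T'$,
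\begin{equation}\label{eq:F}
\|F(t)-\Id\|_\cB\leq C\int_0^t\|\wh\Sigma\|_\cB\,d\tau\leq C\int_0^t\cN\,d\tau\leq C(M)\,t^{1/20}.
\end{equation}
This is at most $\theta/2$ if $T$ is small, independently of $\ell$. The balls stay separated on $[0,T')$, and $u$ stays bounded in $H^1$ by \eqref{eq:ene}. Proposition \ref{p:local} and continuity then imply $T'=T<T_{\max}$. Inequality \eqref{eq:main} follows from \eqref{eq:stat} and \eqref{eq:weight}.

If $Y(0)$ is small, the last statement of Proposition \ref{p:dyn} allows us to replace the right-hand side of \eqref{eq:F} with $CY(0)\leq\theta/2$. The argument then works for every $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dil}{\rm(i)}]
Choose $K$ larger than all the $\|\nabla u_0\|_2$ and than $1+\sup_{[0,T]}\|\nabla U\|_2$. Let $T'$ be the supremum of the times $t<\min(T,T_{\max})$ such that $\eta\leq\eta_0$ and $Y\leq2K$ on $[0,t]$. By Propositions \ref{p:dyn} and \ref{p:dil}, \eqref{eq:main} holds on $[0,T')$ with a uniform constant. In particular,
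\begin{equation}\label{eq:eta}
\eta(t)\leq\eta(0)\exp\Bigl(d\int_0^t\|\nabla u\|_\infty\,d\tau\Bigr)\leq C\eta(0).
\end{equation}
By \eqref{eq:g}, the velocity solves on the whole torus
\begin{equation}\label{eq:NSf}
u_t+u\cdot\nabla u-\Delta u+\nabla q=\div g-(\rho_s-1)1_S\dot u.
\end{equation}
By \eqref{eq:v}, \eqref{eq:g1} and $H^1\hookrightarrow L_5$, the $H^{-1}$ norm of the right-hand side is at most $C\phi^{3/10}\|\dot u\|_2$. Also $\phi\leq C(\eta(0)+\ep^d)\to0$. The usual energy estimate for the difference with the strong solution $U$ gives
\begin{equation}\label{eq:zero}
\sup_{[0,T')}\|u-U\|_2+\|u-U\|_{L_2(0,T';H^1)}\leq C\bigl(\|u_0-U_0\|_2+\phi^{3/10}\bigr)\longrightarrow0.
\end{equation}
If $Y$ reached $\frac32K$ before $T'$, then by \eqref{eq:H1} we would have $Y\geq K$ on an interval whose length is bounded from below. On that interval $\|\nabla(u-U)\|_2\geq1$, which contradicts \eqref{eq:zero}. So, far enough in the sequence, $Y\leq\frac32K$ and $\eta\leq\frac12\eta_0$ on $[0,T')$. It follows that $T'=T<T_{\max}$.

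The limit $U$ inherits the bound for $\nabla u$ in \eqref{eq:main}. By interpolation, $u\to U$ in $L_1(0,T;L_\infty)$. Gronwall's lemma then gives the uniform convergence of the flows.
\end{proof}

\section{The proof of convergence}\label{s:limit}

\subsection{The homogenized system}

We return to the setting of Theorem \ref{thm:per}. We first relate the mean stress in a cell to the mean strain. The trace-free part of a matrix $\sigma$ is denoted by $\sigma^\circ$.

\begin{lem}\label{l:law}
There is a function $\omega$, with $\omega(\ell)\to0$ as $\ell\to0$, such that at any time $t>0$ with $\|F-\Id\|_\cB\leq\theta$,
$$\bigl\|\langle\wh\sigma\rangle^\circ-\BB(\langle F\rangle)\langle\wh{Du}\rangle\bigr\|_\infty\leq\omega(\ell)\,\cN.$$
\end{lem}
\begin{proof}
Otherwise there are $\ell\to0$, solutions, times $t$ and points $j\in\Gamma$ for which the difference on the cell of $j$ exceeds $c\,\cN>0$, with $c$ fixed. For $\xi\in\R^d$, set
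$$
\Psi^\ell(\xi):=\frac{\Phi_t(j+\ell\xi)-\Phi_t(j)}\ell\quad\hbox{and}\quad\Sigma^\ell(\xi):=\frac{\Sigma(\Phi_t(j)+\ell\xi)}{\cN}\cdotp
$$
The maps $\Psi^\ell$ preserve the measure and are uniformly bi-Lipschitz. Along a subsequence, they converge locally uniformly to a map $\Psi$ of the same kind, and so do their inverses. By Proposition \ref{p:per}, we may assume that $\Sigma^\ell\rightharpoonup(\nabla w,\tau)$ weakly-$*$ in $L_\infty$. A change of variables shows that $\Sigma^\ell\circ\Psi^\ell\rightharpoonup(\nabla w,\tau)\circ\Psi$.

Apply \eqref{eq:d2} with $|h|=\ell$ to $F$ and to $\wh\Sigma/\cN$. A shift by a basis vector changes $\nabla\Psi^\ell$ and $\Sigma^\ell\circ\Psi^\ell$ by $O(\ell^{1/4})$ in $L_2$ of every unit cell. Their limits are therefore $\Z^d$-periodic. It follows that
$$\Psi(\xi+k)=\Psi(\xi)+Gk\quad(k\in\Z^d),\qquad\hbox{with }\ G=\lim\langle F\rangle(j).$$
Hence the rescaled particles converge to the balls $B(Gk,a)$, and $(\nabla w,\tau)$ is $G\Z^d$-periodic. Since $\Psi(Q)$ is a fundamental domain of volume one, the mean of $(\nabla w,\tau)$ is the limit of $\langle\wh\Sigma\rangle(j)/\cN$.

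The pointwise conditions in the definition of admissibility pass to the limit. In the rescaled form of \eqref{eq:W}, the force is $O(\ell^{1-d/4})$ in $L_{4,\rm loc}$. So $\int\tau:\nabla\varphi=0$ for all smooth, compactly supported $\varphi$ that are affine near each limit ball. By density, this holds for all compactly supported $H^1$ fields that are affine on each ball. Multiplying by the function $\chi$ from the proof of Lemma \ref{l:B}, we get the same identity on $\R^d/G\Z^d$ for periodic $\varphi$.

Let $E$ be the mean of $Dw$, and let $w_E$ be a minimizer in \eqref{eq:cell}. Taking $\varphi$ divergence-free and rigid on the balls shows that $Dw=Dw_E$. Taking $\varphi=w_{E'}-E'x$, for any symmetric trace-free $E'$, then gives
$$
\Bigl(\fint\tau\Bigr):E'=\fint\tau:\nabla w_{E'}=2\fint Dw_E:Dw_{E'}=E':\BB(G)E.
$$
Thus $(\fint\tau)^\circ=\BB(G)E$. As $\BB$ is continuous by Lemma \ref{l:B}, this is a contradiction.
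\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:per}{\rm(ii)}]
By \eqref{eq:main}, $u$ is bounded in $L_\infty(0,T;H^1)$, and $u_t=\dot u-u\cdot\nabla u$ is bounded in $L_2(0,T;L_{3/2})$. Along a subsequence, $u\to U$ in $\cC([0,T];L_2)$, and $U$ has the regularity stated in \eqref{eq:class}. By interpolation, the convergence also holds in $L_1(0,T;L_\infty)$. So $\Phi$ and $\Phi^{-1}$ converge uniformly to the flow $\Phi^U$ of $U$ and to its inverse. As all these maps preserve the measure, weak limits commute with composition. In particular $\rho\rightharpoonup\bar\rho$, and in the sense of distributions
$$\rho\dot u=(\rho u)_t+\div(\rho u\otimes u)\longrightarrow\bar\rho\,(U_t+U\cdot\nabla U).$$

We may also assume that $\sigma\rightharpoonup\sigma^\infty$ in $L_2(0,T;L_5)$. Given a smooth test field, replace it on each ball with its first-order Taylor polynomial, using a cut-off in $B(X_i,(1+\kappa)\ep)$. This gives an element of $\cA$ at distance $O(\ell)$ in $W^1_\infty$. Hence \eqref{eq:W} implies $\bar\rho\,(U_t+U\cdot\nabla U)=\div\sigma^\infty$.

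For each $t$, we have $F\rightharpoonup\nabla\Phi^U_t$. By \eqref{eq:d2}, $|\delta_h\langle F\rangle|\leq C|h|^{1/4}$, so $\langle F\rangle\to\nabla\Phi_t^U$ uniformly in space. Cell averaging does not change weak limits, and $\cN$ is bounded in $L_1(0,T)$. Lemma \ref{l:law} therefore yields
$$(\sigma^\infty)^\circ=\BB(G)DU,\qquad\hbox{where }\ G:=\nabla\Phi^U_t\circ(\Phi^U_t)^{-1}.$$
Thus $(U,G)$ solves $(H)$, and $|G-\Id|\leq\theta$. The lattices become dense, so the bound for $[F]_\gamma$ gives $\|\delta_h^2\nabla\Phi^U_t\|_2\leq\theta|h|^\gamma$ for \emph{all} $h\in\T^d$. Hence $\nabla\Phi_t^U$ is bounded in $B^\gamma_{2,\infty}\hookrightarrow W^1_3$, and $G\in L_\infty(0,T;W^1_3)$.

It remains to prove uniqueness, which also gives the convergence of the whole sequence. Let $(U^1,G^1)$ and $(U^2,G^2)$ be two solutions as in the statement, and let $(U',G')$ be their difference. Then
$$G'_t+U^1\cdot\nabla G'=\nabla U^1\,G'+\nabla U'\,G^2-U'\cdot\nabla G^2.$$
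Since $G^2$ is bounded in $L_\infty\cap W^1_3$ and $H^1\hookrightarrow L_6$, we get
$$\|G'(t)\|_2^2\leq Ct\int_0^t\|U'\|_{H^1}^2\,d\tau.$$
The energy estimate for $U'$ and Lemma \ref{l:B} give
$$
\frac{\bar\rho}2\frac d{dt}\|U'\|_2^2+\|\nabla U'\|_2^2\leq C\|\nabla U^2\|_\infty\bigl(\|U'\|_2^2+\|G'\|_2\|\nabla U'\|_2\bigr).
$$
Therefore $y(t):=\bar\rho\|U'(t)\|_2^2+\int_0^t\|U'\|_{H^1}^2\,d\tau$ satisfies
$$\frac{dy}{dt}\leq C\bigl(1+\|\nabla U^2\|_\infty+t\|\nabla U^2\|_\infty^2\bigr)y.$$
The coefficient is integrable by \eqref{eq:class}, and $y(0)=0$. So $y\equiv0$.
\end{proof}

\subsection{Einstein's law}

We prove Theorem \ref{thm:dil}(ii) by showing that $u$ and $W^\phi$ have the same expansion $U+\phi Z+o(\phi)$ in $L_2(0,T;L_2)$. Let $n$ be the transport of $n_0$ by the flow of $U$, and let $\dot U:=U_t+U\cdot\nabla U$. The field $Z$ will be the solution of
\begin{equation}\label{eq:Z}
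\begin{gathered}
Z_t-\Delta Z+\PP\div(Z\otimes U+U\otimes Z)=\PP\bigl((d+2)\div(nDU)-(\rho_s-1)n\dot U\bigr),\\
Z|_{t=0}=0.
\end{gathered}
\end{equation}

\subsubsection*{The source terms}
The measure $\mu(t):=\phi^{-1}1_{S(t)}dx$ is the image of $\mu_0$ under $\Phi_t$. By part (i), it converges weakly to $n(t)$, and it satisfies \eqref{eq:frost} with a larger constant. Fix $\beta\in(\frac12,1)$ with $2\beta>d-s$. If $h_k$ has frequencies at most $2^k$, then $|h_k|^2\leq C2^{kd}(1+2^k|\cdot|)^{-d-1}*|h_k|^2$. Therefore $\|h_k\|_{L_2(\mu)}^2\leq C2^{k(d-s)}\|h_k\|_2^2$. Summing over a Littlewood--Paley decomposition gives the trace inequality
\begin{equation}\label{eq:trace}
\|h\|_{L_2(\mu)}\leq C\|h\|_{H^\beta}.
\end{equation}

By \eqref{eq:NSf}, the field $z:=(u-U)/\phi$ satisfies
\begin{equation}\label{eq:z}
z_t-\Delta z+\PP\div(z\otimes u+U\otimes z)=f_1+f_2,
\end{equation}
with $f_1:=\phi^{-1}\PP\div g$ and $f_2:=-(\rho_s-1)\PP(\mu\dot u)$. From \eqref{eq:g1}, \eqref{eq:trace} and \eqref{eq:v},
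$$\phi^{-1/2}\|g\|_2\leq C\|Dv\|_{L_2(\mu)}\leq C\|\dot u\|_2.$$
Using \eqref{eq:trace} again, by duality,
$$
\|f_1\|_{H^{-1-\beta}}\leq C\|\dot u\|_2\quad\hbox{and}\quad\|f_2\|_{H^{-\beta}}\leq C\|\dot u\|_2^{1-\beta}\|\dot u\|_{H^1}^\beta.
$$
By \eqref{eq:main}, $f_1$ is bounded in $L_2(0,T;H^{-1-\beta})$ and $t^{\beta/2}f_2$ is bounded in $L_2(0,T;H^{-\beta})$. As $\beta<1$, it follows that $f_2$ is bounded in $L_r(0,T;H^{-\beta})$ for some $r>1$.

Let us identify the weak limits. For a smooth divergence-free $\psi$, \eqref{eq:g2} gives
$$
\frac1\phi\int g:D\psi\,dx=(d+2)\int Dv:D\psi\,d\mu+O\bigl((\ep+\eta)\|\dot u\|_2\bigr),
$$
and $\eta\to0$ uniformly in time by \eqref{eq:eta}. By \eqref{eq:g1} and part (i), $Dv\to DU$ in $L_2(0,T;L_2)$. Since $Dv$ is bounded in $L_2(0,T;H^1)$, the convergence holds in $L_2(0,T;H^\beta)$. Also, $\mu(t)$ is bounded in $H^{-\beta}$ and converges weakly to $n(t)$. Hence $f_1\rightharpoonup(d+2)\PP\div(nDU)$.

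Next, $\mu\dot u=(\mu u)_t+\div(\mu u\otimes u)$. By \eqref{eq:trace} and part (i), this tends in the sense of distributions to $(nU)_t+\div(nU\otimes U)=n\dot U$. So $f_1+f_2$ converges weakly to the right-hand side of \eqref{eq:Z}.

\subsubsection*{The expansion of $u$}
We test \eqref{eq:z} with $(1-\Delta)^{-1}z$. As $u$ and $U$ are bounded in $L_\infty(0,T;L_6)$, we get
\begin{multline*}
\frac12\frac d{dt}\|z\|_{H^{-1}}^2+\|z\|_2^2\leq\|z\|_{H^{-1}}^2+C\|z\|_2^{3/2}\|z\|_{H^{-1}}^{1/2}\\
+\|f_1\|_{H^{-2}}\|z\|_2+\|f_2\|_{H^{-1}}\|z\|_{H^{-1}}.
\end{multline*}
Thus $z$ is bounded in $L_2(0,T;L_2)$. The same inequality shows that \eqref{eq:Z} has at most one solution in that space.

Because $L_{3/2}\hookrightarrow H^{-\beta}$, the convection term of \eqref{eq:z} is now bounded in $L_2(0,T;H^{-1-\beta})$. The energy estimate for the heat equation then bounds $z-e^{t\Delta}z(0)$ in $L_2(0,T;H^{1-\beta})$. Its time derivative is bounded in $L_1(0,T;H^{-2})$. By the Aubin--Lions--Simon lemma \cite{S}, it is relatively compact in $L_2(0,T;L_2)$. Furthermore, $e^{t\Delta}z(0)\to0$ in that space, since $z(0)\to0$ in $H^{-1}$. Every limit point solves \eqref{eq:Z}, so $z\to Z$ in $L_2(0,T;L_2)$.

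\subsubsection*{The expansion of $W^\phi$}
Let $e:=W^\phi-U$ and $\rho^\phi:=1+(\rho_s-1)\phi n^\phi$. We combine the energy inequality for $(E_\phi)$ with the momentum equation tested by $U$ and the mass equation tested by $|U|^2/2$. This gives
\begin{multline*}
\frac12\int\rho^\phi|e(t)|^2\,dx+\int_0^t\|\nabla e\|_2^2\,d\tau\leq-\int_0^t\!\!\int\rho^\phi(e\cdot\nabla U)\cdot e\,dx\,d\tau\\
-\phi\int_0^t\!\!\int n^\phi\bigl((\rho_s-1)\dot U\cdot e+(d+2)DU:De\bigr)dx\,d\tau.
\end{multline*}
By Gronwall's lemma, $z^\phi:=e/\phi$ is bounded in $L_\infty(0,T;L_2)\cap L_2(0,T;H^1)$. In particular $W^\phi\to U$ in that space. Uniqueness for the transport equation with the Lipschitz field $U$ then gives $n^\phi(t)\rightharpoonup n(t)$ weakly-$*$ for all $t$. Hence $n^\phi W^\phi\to nU$ in $L_2(0,T;H^{-1})$. Now,
\begin{multline*}
\bigl(z^\phi+(\rho_s-1)\PP(n^\phi W^\phi)\bigr)_t=\Delta z^\phi+(d+2)\PP\div(n^\phi DW^\phi)\\
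-\PP\div\bigl(z^\phi\otimes W^\phi+U\otimes z^\phi+(\rho_s-1)n^\phi W^\phi\otimes W^\phi\bigr).
\end{multline*}
By \cite{S}, the quantity under the time derivative is relatively compact in $L_2(0,T;H^{-1})$. So is $z^\phi$, and by interpolation $z^\phi$ is relatively compact in $L_2(0,T;L_2)$. Passing to the limit in the last equation gives \eqref{eq:Z}. Therefore $z^\phi\to Z$, and
$$\phi^{-1}\|u-W^\phi\|_{L_2(0,T;L_2)}=\|z-z^\phi\|_{L_2(0,T;L_2)}\longrightarrow0.$$
Theorem \ref{thm:dil} is proved.\qed

\section{Appendix}

We collect here two liftings, the proof of Lemma \ref{l:diff}, the properties of $\BB$, and the local theory for $(FS)$.

\begin{lem}\label{l:lift}
Let the configuration be $\kappa$-separated.

{\rm(a)} For any divergence-free $h\in H^1(B_i)$, there is a divergence-free field $h'$ in $H^1_0(B(X_i,(1+\kappa)\ep))$ with $Dh'=Dh$ in $B_i$ and $\|\nabla h'\|_2\leq C_\kappa\|Dh\|_{L_2(B_i)}$.

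{\rm(b)} For any reaction $\Theta$, there is $\varphi\in\cA$ with $\div\varphi=\tr\Theta$ in $\T^d$, $D\varphi=\Theta$ in $S$, and $\|\nabla\varphi\|_2\leq C_\kappa\|\Theta\|_2$.
\end{lem}
\begin{proof}
(a) The statement is scale invariant, so let $\ep=1$. By Korn's inequality, we may subtract a rigid field so that $\|h\|_{H^1(B_i)}\leq C\|Dh\|_{L_2(B_i)}$. Extend $h$ to an $H^1_0$ field on the larger ball. Its divergence is supported in the shell and has mean zero. We remove it with the Bogovski\u\i\ operator of the shell \cite[Chap.~III]{Ga}.

(b) Let $\varphi_1:=\nabla\Delta^{-1}\tr\Theta$. Apply (a) to $h_i:=\Theta|_{B_i}(x-X_i)-\varphi_1$, and set $\varphi:=\varphi_1+\sum h_i'$. Since $D\varphi$ is constant on each ball, $\varphi$ is affine there.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:diff}]
Regard $z$ as the map $j\mapsto z(j+\ell\,\cdot)$ from the finite group $\Gamma$ to $L_2(Q)$. Its norm at $j$ is $z^\flat(j)$. Expand it as $\sum z_ke^{2\pi ik\cdot j}$, over $k\in\Z^d\cap(-\frac m2,\frac m2]^d$. By Parseval's identity,
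$$\|\delta_h^2z\|_2^2=\sum_k|e^{2\pi ik\cdot h}-1|^4\|z_k\|_{L_2(Q)}^2.$$
Fix $n\geq0$ and a direction $\alpha$, and take $h=\ell\max(1,\lfloor m2^{-n-2}\rfloor)e_\alpha$. Whenever $2^n\leq|k_\alpha|<2^{n+1}$, we have $\frac18\leq|k\cdot h|\leq\frac12$ and $|h|\leq2^{-n}$. So the part $z^{(n)}$ of $z$ with $2^n\leq\max_\alpha|k_\alpha|<2^{n+1}$ satisfies $\|z^{(n)}\|_2\leq C2^{-nr}[z]_r$. The Cauchy--Schwarz inequality and interpolation give
$$\|(z^{(n)})^\flat\|_q\leq C2^{n(\frac d2-\frac dq-r)}[z]_r,\qquad2\leq q\leq\infty.$$
For $\delta_hz^{(n)}$, with any $h\in\Gamma$, we get the same bound times $C(2^n|h|)^{1/4}$. Since $\gamma/2>3d/10$ and $\gamma>d/2+1/4$, summing over $n$ proves \eqref{eq:d1} and \eqref{eq:d2}.

Next, $\|\delta_h^2z\|_4\leq\|\delta_h^2z\|_\infty^{1/2}\|\delta_h^2z\|_2^{1/2}\leq2|h|^{\gamma/2}\|z\|_\cB$. The identity $\delta_h=\frac12\delta_{2h}-\frac12\delta_h^2$ shows that $\lambda:=\max_{h\neq0}|h|^{-\gamma/2}\|\delta_hz\|_4$ satisfies $\lambda\leq2^{\gamma/2-1}\lambda+\|z\|_\cB$. As $\gamma<2$, this is the first part of \eqref{eq:d3}. The second part follows from
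$$\delta_h^2(zz')=z(\cdot+2h)\,\delta_h^2z'+2(\delta_hz)(\cdot+h)\,\delta_hz'+(\delta_h^2z)\,z'.\qedhere$$
\end{proof}

\begin{lem}\label{l:B}
On the set $|G-\Id|\leq\frac12-a$, the map $\BB$ is bounded and Lipschitz, and $E:\BB(G)E\geq2|E|^2$.
\end{lem}
\begin{proof}
The lower bound is Jensen's inequality. Lemma \ref{l:lift} holds uniformly on the tori $\R^d/G\Z^d$, and its part (a), applied to $Ex$, gives the upper bound.

Let $\chi_0$ be a mollification of $1_Q$ at a small scale depending on $a$, and put $\chi(x):=\chi_0(G^{-1}x)$. Then $\sum_k\chi(\cdot-Gk)=1$. Moreover, $\chi=1$ on $B(0,a)$, and $\chi=0$ on the other balls $B(Gk,a)$. For $G'$ close to $G$, set
$$\zeta(x):=\sum_{k\in\Z^d}\chi(x-Gk)(G'-G)k.$$
This field is constant on each ball, $|\nabla\zeta|\leq C|G'-G|$, and $\zeta(x+Gk)=\zeta(x)+(G'-G)k$.

Let $w'$ be a minimizer for $(G',E)$, and put $w(x):=w'(x+\zeta(x))-E\zeta(x)$. Then $w$ is rigid on the balls, and $w-Ex$ is $G\Z^d$-periodic. Its divergence vanishes on the balls, has mean zero, and is $O(|G'-G||E|)$ in $L_2$. We correct it by Lemma \ref{l:lift}(b), and obtain
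$$E:\BB(G)E\leq E:\BB(G')E+C|G'-G||E|^2.$$
Exchanging $G$ and $G'$ completes the proof.
\end{proof}

The last result is essentially classical; compare \cite{T}. We give the argument because we need several balls and smoothness for $t>0$.

\begin{prop}\label{p:local}
Let the closed initial balls be disjoint, and let $u_0\in\cV$. Then $(FS)$ has a unique maximal strong solution, on an interval $[0,T_{\max})$. If $T_{\max}<\infty$, then either $\|u\|_{H^1}$ is unbounded or the distance between the balls is not bounded from below. For $t>0$, the functions $X_i$, $R_i$, $u$ and $p$ are smooth, up to the boundary of each phase.
\end{prop}
\begin{proof}
Let $X^0$ be the initial centers. Choose smooth divergence-free fields $b_i[\xi]$, linear in $\xi\in\R^d$, equal to $\xi$ near $\overline B_i(0)$, and supported in disjoint larger balls. For $X$ near $X^0$, let $\Lambda_X$ be the time-one flow of $\sum b_i[X_i-X_i^0]$. It preserves the volume, depends smoothly on $X$, and is the translation by $X_i-X_i^0$ near $\overline B_i(0)$.

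Write $u\circ\Lambda_X=\nabla\Lambda_X\,w$, and transform the test fields in the same way. Then $w$ lies in the fixed space $\cV_0$ of the initial configuration. Let $\cH$ be the closure of $\cV_0$ in $L_2(\rho_0\,dy)$, and let $\cD:=\{w\in\cV_0:\ w\in H^2(\Omega(0))\}$. System $(FS)$ amounts to $\int\rho\dot u\cdot\varphi+2\int Du:D\varphi=0$ for all $\varphi\in\cV$, and this becomes
\begin{equation}\label{eq:abs}
\mathsf M(X)w_t+\mathsf A(X)w=\mathsf Q(X)(w,w),\qquad X_i'=\fint_{B_i(0)}w.
\end{equation}
The operators $\mathsf M(X):\cH\to\cH$ and $\mathsf A(X):\cD\to\cH$ are bounded. For $\mathsf A$, this follows by integration by parts, since the test fields are rigid on the spheres. The bilinear map $\mathsf Q(X)$ contains at most one derivative, so
$$\|\mathsf Q(X)(w,w')\|_\cH\leq C\|w\|_{H^1}\|w'\|_{H^1}^{1/2}\|w'\|_\cD^{1/2}.$$
All three depend smoothly on $X$.

We have $\mathsf M(X^0)=\Id$. By $H^2$ regularity for the Stokes system \cite[Chap.~IV]{Ga}, $\mathsf A(X^0)$ is self-adjoint and nonnegative, with domain $\cD$ and form domain $\cV_0$. Let
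$$\mathbb E_T:=H^1(0,T;\cH)\cap L_2(0,T;\cD)\cap\cC([0,T];\cV_0).$$
The map $w\mapsto(w_t+\mathsf A(X^0)w,w(0))$ is an isomorphism from $\mathbb E_T$ onto $L_2(0,T;\cH)\times\cV_0$, uniformly for $T\leq1$. On bounded subsets of $\mathbb E_T$ we have $|X-X^0|=O(T)$. So the remaining terms of \eqref{eq:abs} have size and Lipschitz constant $O(T^{1/4})$ in $L_2(0,T;\cH)$. The contraction principle gives existence and uniqueness. For fixed $N$, $\ep$ and $\rho_s$, the time depends only on $\|u_0\|_{H^1}$ and on the distance between the balls. This proves the continuation criterion.

For smoothness, we use the parameter trick of S.~Angenent \cite{A}. The pair $(w,X)(\lambda t)$ solves \eqref{eq:abs} with $\mathsf A$, $\mathsf Q$ and the right-hand side of the second equation multiplied by $\lambda$. The fixed point depends smoothly on $\lambda$ near $1$. Hence $(t\partial_t)^kw\in\mathbb E_T$ for all $k$, and $w\in\cC^\infty((0,T);\cD)$. Elliptic regularity for the Stokes system, applied in turn to $w$ and to its time derivatives, gives smoothness in space.
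\end{proof}

\end{document}
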